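\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hg}{\hat g}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\parthead}[1]{\vspace*{0.8cm}\noindent{\bf #1}\par\nobreak\vspace*{0.4cm}}

\begin{document}

\begin{center}
{\bf NON-DISCRETENESS OF THE DENSITIES AT INFINITY OF\\
EMBEDDED MINIMAL HYPERSURFACES IN EUCLIDEAN SPACE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{0.8cm}

{\small
For every $p\geq3$ we construct a sequence of properly embedded minimal
hypersurfaces in $\R^{p+1}$ whose projective volumes converge to a finite limit
and are strictly smaller than it. This answers negatively, for all $p\geq 3$ and
already in codimension one, Tkachev's question whether the set of projective
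volumes is discrete. Each hypersurface has one end, asymptotic to a cone with
smooth link. As a corollary, every sphere $S^p$, $p\geq3$, contains embedded minimal
hypersurfaces of bounded volume and infinitely many topological types.
\par}

\vspace*{0.6cm}

Let $M$ be a $p$-dimensional manifold without boundary, properly and minimally
immersed in $\R^n$. Its {\it projective volume} is
\begin{equation}
V_p(M)=\lim_{R\to\infty}\frac1{\ln R}\int\limits_{M\cap\{1<|X|<R\}}\frac1{|X|^p}.
\label{defV}
\end{equation}
By the monotonicity formula $V_p(M)=\omega_p\Theta(M)$, where $\omega_p$ is the
volume of the unit sphere $S^{p-1}$ and $\Theta(M)$ is the {\it density at
infinity}. Tkachev \cite{T} proved that $M$ has at most $2^p\Theta(M)$ ends, and
Q.~Chen \cite{Ch} removed the factor $2^p$. Tkachev also considered the integral
$Q_p(M)=\int_M|X^\bot|^2|X|^{-p-2}$, with the origin off $M$, showed that it equals
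$V_p(M)/p$, and asked whether the set of its possible values is discrete
\cite[Remark 1]{T}.

Several results point to a positive answer. The value $\Theta=1$ is isolated
\cite{A}. The density is an integer for surfaces of finite total curvature
\cite{JM} and for submanifolds confined to a slab \cite[Theorem 7.1]{CM}.
The known hypersurfaces of finite density include those with planar ends
\cite{FP}, those of cohomogeneity one \cite{Al,AB}, and those on one side of an
area minimizing cone \cite{HS}. They are not known to have accumulating densities.

In the opposite direction, the volumes of {\it closed} minimal hypersurfaces of a
sphere can accumulate. This happens for Lawson's surfaces in $S^3$ \cite{L,HHT} and
for the examples of Hsiang \cite{H} and Kapouleas--Zou \cite{KZ} in $S^4$. But the
cones over these hypersurfaces are singular, and there is no general way to replace
an unstable cone by a smooth complete hypersurface asymptotic to it. In higher
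codimension the difficulty can be bypassed, for instance by putting a Lawson surface
in place of the round sphere in the three-dimensional catenoid. That device is not
available for hypersurfaces.

In this paper we show that the answer is negative for embedded hypersurfaces of every
dimension $p\geq3$. In part 2 we construct, for all large $m$, a properly embedded
minimal hypersurface $M_m\subset\R^{p+1}$ asymptotic to a regular cone, whose link is
the connected sum of $2m$ copies of $S^1\times S^{p-2}$. In part 3 we find the first
two terms in the expansion of its density. For example, in $\R^4$
$$
\Theta(M_m)=1+\frac\pi2-\frac{\ln2}{m}+O(m^{-2}).
$$
Thus the density bounds the number of ends, but not the topology of the end of a
one-ended hypersurface. The links are embedded minimal hypersurfaces of $S^p$ with
bounded volume and infinitely many topological types. Such families were known for
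$p=3$ \cite{L} and $p=4$ \cite{KZ}; see \cite{W} for further topological types in
$S^4$. We know of no earlier construction that covers all $p$.

We obtain $M_m$ by desingularizing the union of a hyperplane and a hypersurface $N$
invariant under $O(2)\times O(p-1)$. They meet along a copy of $S^1\times\R^{p-2}$
which avoids the axis of rotation, and this is why no vertex appears.
Desingularization by Scherk's surface goes back to Traizet \cite{Tr} and Kapouleas
\cite{K}; see also \cite{KW}, and \cite{Ng} for noncompact intersection curves. Our
symmetries are those of the Costa--Hoffman--Meeks surfaces \cite{HM}. Other higher
dimensional relatives of Scherk's surfaces were constructed in \cite{P,CH}. In our
situation the intersection is noncompact, has any dimension, and carries handles whose
size grows linearly. We obtain estimates uniform at all scales by working in a
hyperbolic metric and comparing the linearized problem with a Neumann problem on a half
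of $N$.

\parthead{1. The two model surfaces and their Jacobi operators}

We fix $p\geq3$ and write the points of $\R^{p+1}$ as
$$
X=(\rho e^{i\theta},x,\xi)\in{\mathbb C}\times\R^{p-2}\times\R,\qquad
r=|X|,\qquad\sigma=(|x|^2+\xi^2)^{1/2}.
$$
Let $\Pi=\{\xi=0\}$. For a hypersurface with unit normal $\nu$, the symbols $A$, $H$,
$\Delta$ denote the Euclidean second fundamental form, mean curvature and Laplacian.
The sign of $H$ is such that its derivative under the variation $v\nu$ is
$(\Delta+|A|^2)v$.

Off the axis $\{\rho=0\}$, the metric $\hg=\rho^{-2}|dX|^2$ is the product of the
hyperbolic space $\HH^p=\{(\rho,x,\xi):\rho>0\}$ and the unit circle. Let $\G$ be the
group generated by the dilations and the translations in $x$. It preserves $\hg$,
$\theta$ and $\Pi$, and acts transitively on $\HH^{p-1}=\HH^p\cap\{\xi=0\}$. The
quantity $\rho H$ is $\G$-invariant. It differs from the mean curvature in the metric
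$\hg$ by a constant multiple of the normal derivative of $\ln\rho$. We use the Jacobi
operator in the $\G$-invariant form
\begin{equation}
Lu=\rho\,(\Delta+|A|^2)(\rho u),
\label{defL}
\end{equation}
which is symmetric with respect to Euclidean area. A function or tensor is called
{\it tame} if it is bounded, with all its derivatives, in the metric $\hg$.

We need the following standard facts \cite{LM,NP}. Consider a second order elliptic
operator on a manifold with cylindrical ends, with the Dirichlet condition if there is
a boundary. Suppose that its coefficients converge exponentially to translation
invariant ones. On H\"older spaces with an exponential weight whose exponent is not
the real part of an indicial root, the operator is Fredholm. Its range is the
annihilator of the solutions of the adjoint equation with the dual weight. Solutions
of at most exponential growth have asymptotic expansions in the solutions of the limit
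equation. The variable $\ln r$ reduces conical ends to this case.

\medskip
{\it Example} 1. Let $N$ be the minimal hypersurface $\rho=f(\sigma)$, where
$$
\frac{f''}{1+f'^2}+(p-2)\frac{f'}\sigma=\frac1f,\qquad f(0)=1,\quad f'(0)=0 .
$$
It is classical \cite{Al,AB}; we recall its behaviour. Write the profile curve as
$(\sigma,\rho)=r(\cos\phi,\sin\phi)$. Let $\alpha$ be the angle from the radius vector
to the tangent, and put $\mu=\sin\phi\cos^{p-2}\phi$. With dots denoting derivatives in
arc length,
$$
\dot r=\cos\alpha,\qquad r\dot\phi=\sin\alpha,\qquad
r\dot\alpha=(\ln\mu)_\phi\cos\alpha-p\sin\alpha .
$$
Hence $r(\mu\cos\alpha)\dot{}=p\mu\sin^2\alpha$, so $\mu\cos\alpha$ is positive and
increasing. It follows that $r\to\infty$ and that $(\phi,\alpha)$ tends to the unique
equilibrium, which is a hyperbolic sink. The equation turns the tangent back whenever it
approaches one of the coordinate directions. So $f$ is defined on $[0,\infty)$ and
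$f'>0$ for $\sigma>0$. Moreover, $N$ is asymptotic, at a polynomial rate and with all
derivatives, to the cone $C$ over
$$
S^1(r_1)\times S^{p-2}(r_2),\qquad r_1^2=\frac1{p-1},\quad r_2^2=\frac{p-2}{p-1}.
$$

We have $N=N_0\times S^1$ with $N_0\subset\HH^p$. Put $N_0^+=N_0\cap\{\xi\geq0\}$ and
$S_0=\partial N_0^+$. Both $N_0\subset\HH^p$ and $S_0\subset\HH^{p-1}$ have tame second
fundamental forms and tubular neighbourhoods of uniform width, since they are
asymptotic to dilation invariant submanifolds with compact links. Let $y$ be the signed
hyperbolic distance to $\HH^{p-1}$. Let $(t,w)$, $t\in S_0$, be Fermi coordinates around
$S_0$ in $\HH^{p-1}$. Near $S_0\times S^1$ we then have
\begin{equation}
\hg=dy^2+\cosh^2\!y\,(dw^2+g_w)+d\theta^2,
\label{metric}
\end{equation}
where $g_w$ is a tame family of metrics on $S_0$. Here $N_0$ is a graph $w=w_0(t,y)$,
with $w_0$ even in $y$ and $w_0(t,0)=0$. We use $(t,y)$ as coordinates on $N_0$ near
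$S_0$. The operator (\ref{defL}) of $N$, acting on functions independent of $\theta$,
is denoted by $J$.

\bigskip
{\bf Lemma 1.} {\it For tame functions $F$ on $N_0^+$ and $a$ on $S_0$, the problem
$$
Jv=F\ \mbox{ in }N_0^+,\qquad\partial_yv=a\ \mbox{ on }S_0
$$
has a tame solution. For $a=0$ there is also a bounded linear solution operator
$F\mapsto v$ on $L^\infty(N_0^+)$.}

\medskip
{\it Proof.} We first show that $J:C^{2,1/2}(N_0)\to C^{0,1/2}(N_0)$ is onto, the norms
being taken in $\hg$. In Euclidean terms, we consider $\Delta+|A|^2$ on functions that
are $O(r)$ and independent of $\theta$. For the spherical harmonics of degree $l$ on
$S^{p-2}$, the indicial equation is
$$
\gamma(\gamma+p-2)=(p-1)\Bigl(\frac{l(l+p-3)}{p-2}-1\Bigr).
$$
For $l=0$ the roots have real parts in $(2-p,0)$. For $l=1$ they are $0$ and $2-p$. For
$l\geq2$ they lie outside $[1-p,1]$. So the operator is Fredholm, and it suffices to
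show that a Jacobi field $v=O(r^{1-p})$ independent of $\theta$ vanishes.

Let $v_l(\sigma)$ be the coefficient of a harmonic of degree $l$ in $v$. Then $v_0=0$,
because it decays faster than both indicial roots allow. The translations in $(x,\xi)$
give the solution $v_*=f'(1+f'^2)^{-1/2}$ of the equation with $l=1$. It is positive for
$\sigma>0$ and has a positive limit at infinity. Thus $v_1$, being a multiple of $v_*$,
vanishes. For $l\geq2$ the quotient $v_l/v_*$ tends to zero at $0$ and at $\infty$ and
obeys the maximum principle, so $v_l=0$.

Hence $J$ has a bounded linear right inverse, which we may take to preserve evenness in
$\xi$. For tame data, subtract a tame function with normal derivative $a$, reflect
evenly, solve, and apply boundary regularity for the Neumann problem. For
$F\in L^\infty$, reflect evenly and first solve $(J-\lambda)v'=F$ by the maximum
principle, with a large constant $\lambda$. The remaining equation
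$J(v-v')=-\lambda v'$ has a H\"older right side. \qed

\medskip
{\it Example} 2. Let $\Sc$ be the half of Scherk's surface given by
$$
\sinh W\sinh Y=\cos Z,\qquad Y\geq0,\qquad Z\in\R/2\pi{\mathbb Z}.
$$
Its boundary consists of the two lines $Y=\cos Z=0$, and it has three ends. The
{\it wall} is asymptotic to the half-cylinder $\{W=0,\ Y\geq0\}$. The two {\it wings}
are asymptotic to the half-strips $\{Y=0,\ \pm W\geq0,\ \pm\cos Z\geq0\}$. Put
$d=(1+W^2+Y^2)^{1/2}$. Each end is a graph over its flat model of a function which is
$O(e^{-d})$ with all derivatives. The unit normal is
$$
\Bigl(\tanh Y,\ \tanh W,\ \frac{\sin Z}{\cosh W\cosh Y}\Bigr).
$$
Thus $\tanh Y$ is a Jacobi field. It is positive in the interior, and it vanishes on
$\partial\Sc$ with nonzero conormal derivative. Since $Y$ is harmonic and
$|\nabla Y|=1/\cosh W$, the Jacobi operator $L_\Sc$ satisfies
\begin{equation}
L_\Sc(Y\tanh Y)=|A_\Sc|^2=\frac2{\cosh^2W\cosh^2Y}.
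\label{shear}
\end{equation}

In the variables $s=\sinh|W|$, $s'=\sinh Y$ the area element is
$(1-s^2s'^2)^{-1/2}ds\,ds'$, and $\Sc$ covers the region $\{s,s'>0,\ ss'<1\}$ four
times. Substituting $\tau=ss'$, we find that the area of $\Sc\cap\{|W|,Y<T\}$ is
\begin{equation}
4\int_0^1\frac{2\ln\sinh T-\ln\tau}{\sqrt{1-\tau^2}}\,d\tau=4\pi T-2\pi\ln2+o(1).
\label{deficit}
\end{equation}
The three flat models have total area $4\pi T$ in the same region.

\bigskip
{\bf Lemma 2.} {\it Let $0<\beta<1$, and let $F$ be a function on $\Sc$ which is
$O(e^{-\beta d})$ with all derivatives. There are a unique function $\varphi$ with the
same decay and a unique constant $a$ such that
$$
L_\Sc\varphi+a|A_\Sc|^2=F,\qquad\varphi|_{\partial\Sc}=0 .
$$
They depend linearly and continuously on $F$, and
$a\int|A_\Sc|^2\tanh Y=\int F\tanh Y$.}

\medskip
{\it Proof.} The indicial roots are the integers on the wall and the nonzero integers on
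the wings, so the problem for $L_\Sc$ is Fredholm. A decaying Jacobi field $v$ with zero
boundary values satisfies
$$
\int\tanh^2Y\,\Bigl|\nabla\frac v{\tanh Y}\Bigr|^2\leq\int|\nabla v|^2-|A_\Sc|^2v^2=0 .
$$
So it is a multiple of $\tanh Y$, and hence zero. A Jacobi field $v=O(e^{\beta d})$ with
zero boundary values decays on the wings and is asymptotic to $c_0+c_1Y$ on the wall.
Green's formula for $v$ and $\tanh Y$ gives $c_1=0$. Then $v-c_0\tanh Y$ decays and
therefore vanishes. Thus $L_\Sc$ is injective, and its range is the annihilator of
$\tanh Y$. \qed

\medskip
Let $\E$ be the class of functions on $S_0\times\Sc$ all of whose derivatives are
$O(e^{-\beta d})$ for every $\beta<1$, uniformly in $t\in S_0$. Applying Lemma 2 for
each $t$, we see that $F\in\E$ gives $\varphi\in\E$ and a tame function $a(t)$.

\parthead{2. The construction of the hypersurfaces}

Let $\Sigma_m$ be the orientable surface of genus $m-1$ with three punctures.

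\bigskip
{\bf Theorem 1.} {\it For every $p\geq3$ and every sufficiently large integer $m$ there
is a properly embedded minimal hypersurface $M_m\subset\R^{p+1}$ without boundary,
diffeomorphic to $\Sigma_m\times\R^{p-2}$. As $R\to\infty$, the hypersurfaces
$R^{-1}M_m$ converge, smoothly away from the origin and with multiplicity one, to the
cone over a closed embedded minimal hypersurface $\Gamma_m\subset S^p$. The link
$\Gamma_m$ is diffeomorphic to the connected sum of $2m$ copies of $S^1\times S^{p-2}$.}

\bigskip
Put $\eps=1/m$. We first build an approximation $M^+$ to one half of $M_m$, bounded by
the $2m$ half-planes
$$
P_j=\{\xi=0,\ \theta=\theta_j\},\qquad\theta_j=(j+\tfrac12)\pi\eps .
$$
Lemma 3 will make its mean curvature small, and Lemma 4 will invert its Jacobi operator.
All constants are independent of $\eps$.

Fix a tame vector field ${\mathcal T}$ near $N_0$ in $\HH^p$ which is uniformly
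transversal to $N_0$, invariant under $\xi\mapsto-\xi$, and equal to $\partial_w$ near
$S_0$. For a small function $h$ on $N_0^+$, let $N_h$ be the hypersurface obtained by
flowing each point along ${\mathcal T}$ for the time $h$. Near $S_0$ it is the graph
$w=w_0+h$. Let $\F(h)$ be the quantity $\rho H$ for $N_h\times S^1$, viewed as a function
on $N_0^+$. Then $\F(0)=0$ and $\F'(0)h=J(\kappa h)$, where $\kappa$ is the normal
component of ${\mathcal T}$ in the metric $\hg$. On $S_0$ we have $\kappa=1$ and
$\partial_y\kappa=0$.

We take
$$
h=\sum_{j=1}^4\eps^jh_j,\qquad\varphi=\sum_{j=1}^4\eps^j\varphi_j .
$$
The $h_j$ are tame, and are extended tamely a little across $S_0$. The $\varphi_j$ belong
to $\E$ and vanish on $S_0\times\partial\Sc$. For each $t\in S_0$, form the normal graph
of $\varphi(t,\cdot)$ over $\Sc$. On its three ends, cut off the exponentially small
graph functions over the flat models between $d=\eps^{-1/2}$ and $d=2\eps^{-1/2}$. Now
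map $m$ periods of the {\it layer} $\{d\leq3\eps^{-1/2}\}$ into $\R^{p+1}$ by
\begin{equation}
w=\eps W+k(t,\eps Y),\qquad y=\eps Y,\qquad\theta=\eps Z,\qquad\mbox{where } k=w_0+h .
\label{Phi}
\end{equation}
The flat part of the wall goes into $N_h\times S^1$, and we continue it by the rest of
$N_h\times S^1$. The flat parts of the wings go into $\Pi$. We continue them by the
sectors $\cos m\theta\geq0$ on one side of $S_0\times S^1$, and by the sectors
$\cos m\theta\leq0$ on the other side. This defines $M^+\subset\{\rho>0\}$. We keep the
words wall and wings for the continued parts.

In the metric $\eps^{-2}\hg$, the manifold $M^+$ is complete, and its geometry, boundary
and second fundamental form are bounded with all derivatives. We write
$\|\cdot\|_{l}$ and $\|\cdot\|_{l,1/2}$ for the $C^l$ and H\"older norms in this metric.
All functions on $M^+$ will be invariant under $\theta\mapsto\theta+2\pi\eps$. The
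cut-offs only produce errors $O(\eps^\infty)$, that is, smaller than every power of
$\eps$.

In the variables $(t,W,Y,Z)$, the operators $\eps\partial_w$, $\eps\partial_y$,
$\eps\partial_\theta$, $\eps\partial_t$ become
\begin{equation}
\partial_W,\qquad\partial_Y-k_y\partial_W,\qquad\partial_Z,\qquad
\eps\partial_t-k_t\partial_W .
\label{ops}
\end{equation}
Consider, before cutting off, the quantities $\eps\rho H$, $\eps\rho A$, the normalized
area element, and the coefficients of $\eps^2L$, as functions on $S_0\times\Sc$. By
(\ref{metric}) and (\ref{ops}) they have the following two properties.

\smallskip
(E1) They depend smoothly on $\eps\geq0$ as long as $\eps d$ is small. Each derivative in
$\eps$ costs a factor $O(d)$. At $\eps=0$ they reduce to the corresponding quantities of
$\Sc$, with no dependence on the $t$-directions.

(E2) On each end they differ from the same quantities for the flat model by terms that
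contain the graph function, or a derivative of it, as a factor. Hence the difference and
all its derivatives in $\eps$ satisfy the estimates defining $\E$.

\bigskip
{\bf Lemma 3.} {\it The functions $h_j$, $\varphi_j$ can be chosen, independently of
$\eps$, so that $\|\rho H\|_l\leq C_l\,\eps^4$ on $M^+$ for every $l$.}

\medskip
{\it Proof.} The flat model of the wall gives $\rho H=\F(h)$, and those of the wings give
$\rho H=0$. The function $\tanh Y$ tends exponentially to $1$ on the wall and to $0$ on
the wings. So by (E1) and (E2), in the layer,
$$
\eps\rho H=\eps\,\F(h)(t,\eps Y)\tanh Y+\sum_{j=1}^4\eps^jE_j+O(\eps^5),
\qquad E_j\in\E .
$$
The coefficient $E_j$ depends only on the $h_i$, $\varphi_i$ with $i\leq j$. We claim
that
\begin{equation}
E_j=L_\Sc\varphi_j+\partial_yh_j(t,0)\,|A_\Sc|^2+E_j^0,
\label{Ej}
\end{equation}
where $E_j^0\in\E$ involves only the indices $i<j$.

The term with $\varphi_j$ is clear. The value of $h$ enters only through the dependence
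of $g_w$ and $\ln\rho$ on $w$, and these do not contribute at $\eps=0$. The derivative
$k_t$ appears only in terms at least quadratic in $(\eps,k_t)$. Second derivatives of $h$
carry an additional factor $\eps$. So, at order $\eps^j$, the function $h_j$ acts only by
the shear $W\mapsto W+\eps^j\partial_yh_j(t,0)Y$. The normal component of this shear is
$\eps^j\partial_yh_j(t,0)Y\tanh Y$, and (\ref{shear}) gives (\ref{Ej}).

Similarly, the coefficient of $\eps^j$ in $\F(h)$ is $J(\kappa h_j)+F_j^0$, where $F_j^0$
is tame and involves only the indices $i<j$. We now argue by induction on $j$. Lemma 2
gives $\varphi_j\in\E$ and a tame $a_j$ with
$L_\Sc\varphi_j+a_j|A_\Sc|^2=-E_j^0$. Lemma 1 gives a tame $h_j$ with
$J(\kappa h_j)=-F_j^0$ and $\partial_yh_j=a_j$ on $S_0$. After four steps all $E_j$
vanish and $\F(h)=O(\eps^5)$, with all derivatives. \qed

\medskip
From now on $h$ and $\varphi$ are fixed, and $L$ denotes the operator (\ref{defL}) of
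$M^+$.

\bigskip
{\bf Lemma 4.} {\it For small $\eps$ there is a linear operator $F\mapsto u$ such that
$$
Lu=F,\qquad u|_{\partial M^+}=0,\qquad\|u\|_{2,1/2}\leq C\|F\|_{0,1/2}.
$$
}

{\it Proof.} We add to $L$ a potential supported away from the layer, so that the maximum
principle holds. We then show that the resulting solution operator is close to that of a
Neumann problem on $N_0^+$, and remove the potential by means of Lemma 1.

\smallskip
{\it Step} 1. {\it A barrier.} By Lemma 2 there are a constant $a<0$ and a function
$\varphi_*=O(e^{-d/2})$ on $\Sc$, vanishing on the boundary, with
$$
L_\Sc\varphi_*+a|A_\Sc|^2=-e^{-d/2}.
$$
Let $B$ be a smooth positive function on $\Sc$ which, for large $d$, equals $1$ on the
wall, $\cos(Z/2)$ on the wing $|Z|\leq\pi/2$, and $\cos((Z-\pi)/2)$ on the other wing.
Far out on the wings $B$ is a strict supersolution of $L_\Sc$, and
$L_\Sc\varphi_*\leq0$. On the rest of $\Sc$ the quotient $\varphi_*/\tanh Y$ is bounded.
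By the maximum principle on the wings,
\begin{equation}
\varphi_*\geq-C\tanh Y\quad\mbox{on }\Sc .
\label{lower}
\end{equation}

Let $\psi$ be a tame function on $N_0^+$ with $\frac12\leq\psi\leq1$ and
$\psi=1+K_1ay-K_2y^2$ for $y\leq\delta$. The positive constants $K_1$, $K_2$, $\delta$
are chosen below. In the layer put
$$
U=\psi(\eps Y)\tanh Y+K_1\eps\varphi_*+\eps^2B .
$$
Cut off the exponentially small terms as before, and continue $U$ by $\psi+\eps^2$ on the
wall and by $\eps^2B(m\theta)$ on the wings.

We compute $LU$. By (E1), (E2), (\ref{shear}) and $L_\Sc\tanh Y=0$,
$$
L(\psi\tanh Y)=(J\psi+O(\eps))\tanh Y+\eps^{-1}\bigl(K_1a|A_\Sc|^2+E\bigr)+O(e^{-3d/4}).
$$
Here $E\in\E$ is obtained by applying $\partial_\eps(\eps^2L)|_{\eps=0}$ to $\tanh Y$, so
it does not depend on $\psi$. In the layer, the coefficients of $\eps^2L-L_\Sc$ are
$O(\eps d)=O(\eps^{1/2})$. Therefore
$$
L(K_1\eps\varphi_*)=K_1\eps^{-1}\bigl(-a|A_\Sc|^2-e^{-d/2}+O(\eps^{1/2}e^{-d/2})\bigr).
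$$
On $\Pi$ the operator $L$ acts on functions of $\theta$ as $\partial_\theta^2+1$. So there
are $d_0$ and $c>0$ such that $L(\eps^2B)\leq-c$ on the parts of the wings where
$d\geq d_0$, including their continuations. Elsewhere $L(\eps^2B)=O(e^{-d/2}+\eps^2)$.

Choose $K_1$ with $|E|\leq\frac12K_1e^{-d/2}$. Next choose $K_2$ large and $\delta$ small,
so that $J\psi\leq-1$ and $\psi\geq\frac12$ for $y\leq\delta$. Let $\chi:N_0^+\to[0,1]$ be
tame, equal to $0$ for $y\leq\delta/2$ and to $1$ for $y\geq\delta$. Choose $\Lambda>0$
with
\begin{equation}
(\Lambda\chi-J)\psi\geq1\quad\mbox{on }N_0^+ .
\label{psi}
\end{equation}
We regard $\chi$ as a function on $M^+$ supported in the wall. For small $\eps$ we have,
in the layer,
$$
LU\leq(J\psi+O(\eps))\tanh Y-\tfrac14K_1\eps^{-1}e^{-d/2}+L(\eps^2B)+O(\eps^\infty).
$$
The second term on the right controls the region $d\leq d_0$. Beyond it, the third term
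controls the wings and (\ref{psi}) controls the wall. Together with (\ref{lower}) this
gives, for some $c>0$,
\begin{equation}
c\,\eps^2\leq U\leq C,\qquad(\Lambda\chi-L)U\geq c\quad\mbox{on }M^+ .
\label{barrier}
\end{equation}

For fixed $\eps$ the geometry and the coefficients are bounded. By (\ref{barrier}), the
maximum principle for $\Lambda\chi-L$ therefore holds in the class of bounded functions.
Exhausting $M^+$, we obtain for each $F\in L^\infty$ a unique bounded solution $u=PF$ of
$(\Lambda\chi-L)u=F$, $u|_{\partial M^+}=0$, and
$$
\sup|PF|\leq C\sup|F| .
$$
In the same way, (\ref{psi}) and the inequality $\partial_y\psi<0$ on $S_0$ give the
bounded solution operator $P_0$ of $\Lambda\chi-J$ on $N_0^+$ with the Neumann condition.

\smallskip
{\it Step} 2. {\it Comparison of $P$ and $P_0$.} Let $D={\rm supp}\,\chi\times S^1$, which
we identify with a subset of $M^+$. For a bounded function $v$ on $D$, of period
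$2\pi\eps$ in $\theta$, let $\bar v$ be its mean over $\theta$. Put
$$
{\mathcal K}v=\Lambda P(\chi v)|_D,\qquad{\mathcal K}_0v=\Lambda P_0(\chi\bar v)|_D .
$$
We claim that $\|{\mathcal K}-{\mathcal K}_0\|\to0$ as $\eps\to0$, in the operator norm of
$L^\infty$.

Suppose not. Then there are $\eps_i\to0$, functions $|v_i|\leq1$, and points $q_i\in D$
at which $|{\mathcal K}v_i-{\mathcal K}_0v_i|$ is bounded below. Dilate so that
$|q_i|=1$, and pass to a subsequence. The dilates of $N$ converge to a hypersurface
$N_\infty$, which is a dilate of $N$ or the cone $C$. The functions $\chi$ and $\psi$
converge, and (\ref{psi}) persists. We keep the notation $\chi$, $J$ for the limits. By
periodicity, $v_i$ and $\bar v_i$ have the same weak-$*$ limit $v$.

The functions $u_i=P(\chi v_i)$ are uniformly bounded. By interior estimates, they
converge locally uniformly on the part of $N_\infty$ where $\xi>0$. The limit $u$ is
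bounded, independent of $\theta$, and satisfies $(\Lambda\chi-J)u=\chi v$. The functions
$P_0(\chi\bar v_i)$ converge to a bounded solution of the same equation with the Neumann
condition. Such a solution is unique, by (\ref{psi}). So we reach a contradiction once we
show that $u$ also satisfies the Neumann condition.

Fix a point $t_0$ of $N_\infty\cap\Pi$. Since $\G$ is transitive on $\HH^{p-1}$, there is
a field $V=\lambda X+b$, $b\in\R^{p-2}$, which is transversal to $N_\infty$ at $t_0$. Put
$\zeta=\langle V,\nu\rangle$ on the dilated $M^+$. The field $V$ is tangent to $\Pi$ and
to the $P_j$. So $\zeta$ vanishes on $\partial M^+$, and on the wings outside the layer.
As $V$ generates similarities, Lemma 3 gives
$$
(\Delta+|A|^2)\zeta=-\langle V^\top,\nabla H\rangle-\lambda H=O(\eps^3)
$$
on compact sets. Also $|\langle\nabla\eta,\nabla\zeta\rangle|\leq|V|\,|A(\nabla\eta,\cdot)|$
for any function $\eta$.

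Let $\eta(t,w,y)$ be a smooth function supported near $t_0$ and depending only on $t$ for
small $|w|$ and $|y|$. Since $H$ is bounded, $\Delta\eta$ is bounded on $M^+$. By (E1),
the quantity $\eps A(\nabla\eta,\cdot)$ vanishes at $\eps=0$, because the $t$-directions
are flat there. So by (E1) and (E2), $A(\nabla\eta,\cdot)$ is bounded in the layer.
Consequently
$$
(\Delta+|A|^2)(\eta\zeta)=\eta\,(\Delta+|A|^2)\zeta+2\langle\nabla\eta,\nabla\zeta\rangle
+\zeta\Delta\eta
$$
is bounded uniformly in $i$. Both $u_i$ and $\zeta$ vanish on $\partial M^+$, so Green's
formula gives
$$
\int u_i\,L(\eta\zeta/\rho)=\int(\eta\zeta/\rho)\,\chi(\Lambda u_i-v_i).
$$
The part of the layer in the support of $\eta$ has area $O(\eps^{1/2})$, and the rest of
the wings contributes nothing. In the limit we obtain
\begin{equation}
\int u\,J\omega=\int\omega\,\chi(\Lambda u-v),\qquad\omega=\eta\zeta/\rho,
\label{weak}
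\end{equation}
where the integrals are taken over $N_\infty\cap\{\xi>0\}$.

On $N_\infty$ the function $\zeta/\rho$ is even in $y$, and it does not vanish near $t_0$.
Hence every smooth $\omega$ supported near $t_0$, independent of $\theta$ and with
$\partial_y\omega=0$ at $y=0$, is a limit of functions $\eta\zeta/\rho$ as above, with
bounded second derivatives converging almost everywhere. So (\ref{weak}) holds for all
such $\omega$. This means that the even extension of $u$ solves the equation across
$\Pi$, which is the Neumann condition. The claim is proved.

\smallskip
{\it Step} 3. {\it Removal of the potential.} The operator $I-{\mathcal K}_0$ has a
uniformly bounded linear right inverse. Indeed, given $g$, solve $Ju_0=-\chi\bar g$ with
the Neumann condition by Lemma 1, and put $v=g+\Lambda u_0|_D$. Then
$(\Lambda\chi-J)u_0=\chi\bar v$, so that $v-{\mathcal K}_0v=g$. By Step 2 and a Neumann
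series, $I-{\mathcal K}$ also has a uniformly bounded linear right inverse for small
$\eps$.

Given $F$, solve $v-{\mathcal K}v=-\Lambda PF|_D$ and put $u=P(\chi v-F)$. Then
$\Lambda u=v$ on $D$. Hence $Lu=F$, and $\sup|u|\leq C\sup|F|$. The Schauder estimates in
the metric $\eps^{-2}\hg$ give
$\|u\|_{2,1/2}\leq C(\sup|u|+\eps^2\|F\|_{0,1/2})$, which completes the proof. \qed

\medskip
{\it Proof} of Theorem 1. Let $u$ vanish on $\partial M^+$, and consider the hypersurface
$X+\rho u\nu$, $X\in M^+$. Its mean curvature, multiplied by $\rho(X)$, has the form
$\rho H+Lu+{\mathcal Q}(u)$. The geometry is bounded at the scale $\eps$. So, for
$\|u\|_{2,1/2}$ and $\|u'\|_{2,1/2}$ small compared with $\eps$,
$$
\|{\mathcal Q}(u)-{\mathcal Q}(u')\|_{0,1/2}\leq
C\eps^{-3}\bigl(\|u\|_{2,1/2}+\|u'\|_{2,1/2}\bigr)\|u-u'\|_{2,1/2},
$$
and ${\mathcal Q}(0)=0$. By Lemmas 3 and 4, the equation $Lu=-\rho H-{\mathcal Q}(u)$
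defines a contraction, with constant $O(\eps)$, on a ball of radius $C\eps^4$. Its fixed
point gives a minimal hypersurface with the same boundary as $M^+$, and
\begin{equation}
\|u\|_{2,1/2}\leq C\eps^4 .
\label{usmall}
\end{equation}
Higher derivatives are bounded by elliptic regularity.

The rotations by $\pi$ about the $P_j$ are the maps
$(\theta,\xi)\mapsto(2\theta_j-\theta,-\xi)$. Any two of them differ by a rotation in
$\theta$ through a multiple of $2\pi\eps$. So they all send our hypersurface to the same
image. By the reflection principle, the union of the hypersurface and this image is smooth
and minimal in $\{\rho>0\}$.

Near the axis this union is a graph $\xi=\pm\rho u$ over $\Pi\setminus\{\rho=0\}$. By
(\ref{usmall}) the graph function has Euclidean gradient $O(\eps^3)$, and it extends by
zero to $\Pi\cap\{\rho=0\}$. This set has codimension two in $\Pi$. So the extension is a
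Lipschitz weak solution of the minimal surface equation, and hence smooth. Adding
$\Pi\cap\{\rho=0\}$, we obtain a properly immersed minimal hypersurface $M_m$ without
boundary.

Let $M^0$ be the hypersurface obtained in the same way with $h=\varphi=u=0$. It consists
of the whole Scherk surface in the layer, and of pieces of $N$ and $\Pi$ outside it. It is
embedded, with a tubular neighbourhood in $\{\rho>0\}$ of $\hg$-width comparable to
$\eps$. Undo the displacement $h$ by the ambient homeomorphism which flows along
${\mathcal T}$ for the time $-h$, cut off away from $N$ and extended evenly across $\Pi$.
After this, the parametrizations of $M_m$ and $M^0$ differ by $O(\eps)$ in the Lipschitz
norm of the metric $\eps^{-2}\hg$. Hence $M_m$ is embedded, and it is diffeomorphic to
$M^0$.

The map $(\rho,x,\xi)\mapsto(\rho/f(\sigma),x,\xi)$ carries $N\cup\Pi$ to the product of
$\R^{p-2}$ with the union of a cylinder and a plane in $\R^3$. Replace a neighbourhood of
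the circle where they meet by $m$ periods of Scherk's surface. The result is a connected
surface with three ends and Euler characteristic $1-2m$, that is, $\Sigma_m$. Thus $M_m$
is diffeomorphic to $\Sigma_m\times\R^{p-2}$.

All our estimates are invariant under dilations. So $M_m$ has finite density, and every
sequence $R_i^{-1}M_m$, $R_i\to\infty$, has a subsequence converging smoothly away from
the origin, with multiplicity one, to an embedded hypersurface. The limit is a cone by the
monotonicity formula. A tangent cone at infinity with smooth link and multiplicity one is
unique by Simon's theorem \cite{S}. Let $\Gamma_m$ be its link.

For large $R$, the hypersurface $M^0$ meets the sphere $\{r=R\}$ almost orthogonally.
Multiplying $h$, $\varphi$, $u$ by a parameter in $[0,1]$ moves the tangent planes by
$O(\eps)$. Hence $\Gamma_m$ is diffeomorphic to $M^0\cap\{r=R\}$. This section is
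invariant under the group $O(p-2)$ acting on $x$. Its orbit space is obtained from a disc
and an annulus by the same surgery as above. So it is the compact surface
$\overline\Sigma_m$ of genus $m-1$ with three boundary circles, and the orbits $S^{p-3}$
collapse over its boundary. Therefore $\Gamma_m$ is the boundary of the product of
$\overline\Sigma_m$ with a $(p-2)$-disc. That product is an orientable handlebody with $2m$
handles of index one. Its boundary is the connected sum of $2m$ copies of
$S^1\times S^{p-2}$. \qed

\parthead{3. The projective volume of $M_m$ and the set of densities}

The cone of Example 1 has density
$$
\Theta(C)=2\pi r_1r_2^{p-2}\,\frac{\omega_{p-1}}{\omega_p},
$$
which equals $\pi/2$ for $p=3$.

\bigskip
{\bf Theorem 2.} {\it As $m\to\infty$, the hypersurfaces of Theorem {\rm1} satisfy
$$
\Theta(M_m)=1+\Theta(C)-\frac{2\ln2}m\Bigl(\frac{p-2}{p-1}\Bigr)^{(p-1)/2}+O(m^{-2}).
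$$
}

{\it Proof.} We evaluate (\ref{defV}). The measure there is the $\hg$-area with the weight
$\varpi=(\rho/r)^p$, and $\ln\varpi$ has bounded derivatives in $\hg$. Errors that stay
bounded as $R\to\infty$, such as those arising near $r=1$ and $r=R$, do not affect the
limit. We use the notation $V_p$ also for non-minimal hypersurfaces; the estimates below
apply to both the upper and the lower limit. By (\ref{usmall}),
$$
V_p(M_m)=2V_p(M^+)+O(\eps^3).
$$

Compare $M^+$ with the union of its flat models. These are $N_h\times S^1$ and the sectors
of $\Pi$, continued up to the hypersurface $\{w=h\}$ of $\Pi$. On either side of that
hypersurface, the sectors fill half of each $\theta$-circle. So they contribute exactly
$\frac12V_p(\Pi)=\frac12\omega_p$.

The contribution of $N_h\times S^1$ is $\frac12\omega_p\Theta(C)+O(\eps^2)$. Indeed, $N$ is
minimal, so the first variation of the weighted area contains the factor
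$\langle X,\nu\rangle/r$, which tends to zero at infinity. There is no boundary term on
$\Pi$, because ${\mathcal T}$ is normal to $N$ there. Thus the term of order $\eps$ is
$o(\ln R)$, and the remainder is $O(\eps^2\ln R)$.

By (E2), the difference between the weighted area elements of $M^+$ and of its flat models
decays exponentially in $d$. By (E1) and (\ref{deficit}), the total difference over one
period equals $\eps^2(-2\pi\ln2+O(\eps))\,\varpi$ per unit volume of $S_0$. A period has
length $2\pi\eps$ in $\theta$. Hence
$$
V_p(M_m)=\omega_p(1+\Theta(C))-2\eps I\ln2+O(\eps^2),
$$
where
$$
I=\lim_{R\to\infty}\frac1{\ln R}\int\limits_{(S_0\times S^1)\cap\{r<R\}}\varpi
$$
and the integral is taken with respect to the $\hg$-volume.

In Euclidean terms the integrand is $\rho r^{-p}$. The set $N\cap\Pi$ is asymptotic to the
cone over $S^1(r_1)\times S^{p-3}(r_2)$, on which $\rho=r_1r$. Therefore
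$I=2\pi r_1^2r_2^{p-3}\omega_{p-2}$. Since $2\pi\omega_{p-2}=(p-2)\omega_p$ and
$(p-2)r_1^2=r_2^2$, we get $I=\omega_pr_2^{p-1}$. The theorem follows. \qed

\medskip
The coefficient of $1/m$ is not zero. So the densities $\Theta(M_m)$ converge to
$1+\Theta(C)$, and for large $m$ they are strictly smaller than this limit. The limit is
itself the density of the properly immersed disjoint union of $N$ and $\Pi$. Regarding
$\R^{p+1}$ as a subspace of $\R^n$, we obtain the answer to the question of \cite{T} in
dimensions $p\geq3$.

\bigskip
{\bf Corollary 1.} {\it For $3\leq p<n$, the set of values of $Q_p$ on properly immersed
$p$-dimensional minimal submanifolds of $\R^n$ without boundary is not discrete. The values
taken on connected embedded submanifolds with one end already accumulate at
$\omega_p(1+\Theta(C))/p$.}

\bigskip
The volume of the link $\Gamma_m$ equals $\omega_p\Theta(M_m)$. Hence we also have the
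following.

\bigskip
{\bf Corollary 2.} {\it For every $p\geq3$ and all large $m$, the connected sum of $2m$
copies of $S^1\times S^{p-2}$ embeds in the round sphere $S^p$ as a minimal hypersurface of
volume less than $\omega_p(1+\Theta(C))$. The cone over it is the tangent cone at infinity
of a smooth properly embedded minimal hypersurface. In particular, in every sphere of
dimension at least three, the volumes of closed embedded minimal hypersurfaces have a
finite accumulation point, and a volume bound allows infinitely many topological types.}

\bigskip
{\it Remark} 1. The construction needs $p\geq3$, and the case $p=2$ of the question is not
treated here. Nor do we determine the least accumulation point. In $\R^4$ the natural
candidate is $\Theta=2$, the limit of the densities of the cones over Lawson's surfaces
$\xi_{g,1}$. We do not know whether these cones, for large $g$, are tangent cones at
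infinity of smooth complete hypersurfaces.

\end{document}
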